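\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\CP}{\mathbb{C}\mathbf{P}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Spec}{\operatorname{Spec}}
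\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}

\title{On the natural endomorphisms of the\\ algebraic $K$-theory spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the ring of homotopy classes of natural endomorphisms of algebraic
$K$-theory, regarded as a functor from commutative rings to spectra. It is a
square-zero extension of the ring of stable operations in connective
topological $K$-theory. The kernel is the product, over all primes $p$, of the
groups of $p$-adic measures on $p\ZZ_p$, and it is built from Frobenius maps.
These operations are null on the $K$-theory space, yet the simplest of them acts
nontrivially on negative $K$-groups. It follows that uncountably many natural
products on the spectrum induce the tensor product on $K_0$. Nevertheless the
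$K$-theory space and the rings $K_0$ determine the ring spectrum up to a unique
equivalence. We also show that every natural map from $K$-theory to $p$-adic
topological cyclic homology factors uniquely through the $p$-adic cyclotomic
trace.
\end{abstract}

\section{Acknowledgements}

The question studied here, and the plan of answering it over $\Spec(\ZZ)$ by
topological realization, were suggested by the paper \cite{PPR} of Panin,
Pimenov and R\"ondigs. The Quillen--Lichtenbaum theorem and the Bousfield--Kuhn
functor were combined earlier by Carmeli and Luecke \cite{CL}, in their study of
the units of $K(\ZZ)$.

\section{Preliminaries}

Let $K$ be connective algebraic $K$-theory, viewed as a functor from commutative
rings to the $\infty$-category of spectra, and let $\K=\Omega^\infty K$. For two
such functors $E$ and $F$, we write $\map(E,F)$ for the spectrum of homotopy
coherent natural transformations, and $[E,F]$ for its $\pi_0$. A subscript $p$
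on a spectrum denotes $p$-completion, and $\cL_p$ denotes $K(1)$-localization at
$p$. The results quoted from the literature are collected in
Appendix~\ref{app:K} and are referred to as (K1)--(K8).

Morel and Voevodsky \cite{MV} identified $\K$, on smooth schemes, with the
motivic space $\ZZ\times\Gr$. Riou \cite{R} deduced that natural maps
$\K^n\to\K$ correspond, up to homotopy, to natural maps of sets $K_0^n\to K_0$.
For singular and derived schemes see \cite{Z} and \cite{U}. All terms of
Voevodsky's $\Pro^1$-spectrum $\BGL$ are equivalent to $\K$. Using this, Riou
\cite{R} and Panin, Pimenov and R\"ondigs \cite{PPR} showed that over $\ZZ$ the
endomorphisms and the product of $\BGL$ are controlled by $K_0$ as well. An
$E_\infty$-refinement is proved in \cite{NSO2}, and operations on the related
connective theory are treated in \cite{MeV}.

These results concern deloopings in the direction of $\Pro^1$. The spectrum $K$
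of Quillen, Segal and Waldhausen consists of ordinary deloopings, which are not
Grassmannians. If $K$ is regarded as a functor on all small stable
$\infty$-categories, its ring of endomorphisms is $\ZZ$ by a theorem of
Blumberg, Gepner and Tabuada \cite{BGT}. On commutative rings there are more
endomorphisms, such as duality, and we know of no earlier computation of them.

\emph{Our first aim is to compute the ring $[K,K]$.} For a profinite set
$T=\varprojlim T_i$ let $D_p(T)=\varprojlim\ZZ_p[T_i]$ be the group of
$\ZZ_p$-valued measures on $T$. Theorem~\ref{thm:main} gives an exact sequence
\begin{equation}\label{eq:intro}
0\to\prod_p D_p(p\ZZ_p)\to[K,K]\to[\ku,\ku]\to0 ,
\end{equation}
and the kernel has square zero. So each of the uncountably many stable
operations of degree zero in $\ku$ lifts to a natural operation on the spectra
$K(A)$. The kernel has no topological counterpart. The Dirac measure $\delta_p$
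corresponds to
\[
\Phi_p\colon K(A)\xrightarrow{\ \text{Frobenius}\ }K(A/p)
\xrightarrow{\ \text{transfer}\ }K(A).
\]
This operation is naturally null on the space $\K$, but it has infinite order in
$[K,K]$. By Theorem~\ref{thm:negative} it is nonzero on a negative $K$-group of
some finitely generated ring.

\emph{Our second aim is to decide how far the ring spectrum $K$ is determined by
$K_0$.} The uniqueness theorem for the product of $\BGL$ fails for $K$: there
are uncountably many natural associative products inducing the tensor product on
$K_0$, and Theorem~\ref{thm:products} classifies them. What remains true is
Theorem~\ref{thm:unique}. Every functorial connective ring spectrum with
underlying space $\K$ and with the usual ring structure on $\pi_0$ is equivalent
to $K$, and the equivalence is unique up to homotopy.

All of this is derived from one module $M$ over the ring spectrum $K(\ZZ)$. It
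corepresents natural transformations out of $K$, including those with values in
invariants such as $\TC$ (Theorem~\ref{thm:trace}). The kernel
in~\eqref{eq:intro} comes from the difference between $K(\ZZ)_p$ and the
connective cover of $\cL_pK(\ZZ)$.

\subsection{Recollections on motivic homotopy theory}

Let $\Sm$ be the category of smooth commutative $\ZZ$-algebras. Let $\cF$ be the
$\infty$-category of functors from $\Sm$ to spectra, with the objectwise smash
product. By (K1) the functor $\K$ is left Kan extended from $\Sm$. Such
extensions are computed by sifted colimits. These commute with smash powers, and
with $\Omega^\infty$ on connective spectra. Suppose that $E$ is $K^{\wedge n}$,
or a functor to connective spectra with $\Omega^\infty E\simeq\K$. Then
$\map(E,F)$ is the same whether computed on all commutative rings, on
torsion-free rings, or on $\Sm$. We therefore work in $\cF$.

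There is a symmetric monoidal functor $\sigma\colon\cF\to\SH(\ZZ)$ which takes
$\Sigma^\infty_+\Spec A$ to $\Sigma^\infty_{\Pro^1}(\Spec A)_+$. It has a
colimit-preserving right adjoint $\omega$. The spectrum $\BGL$ is an
$E_\infty$-ring, and $\omega\BGL\simeq K$ as $E_\infty$-rings \cite{GS,Ho}.

Topological realization $r$, from $\SH(\ZZ)$ to spectra, is symmetric monoidal
and preserves colimits. Its unstable version $Z\mapsto Z^\tp$ preserves colimits
and finite products. One has $r\BGL\simeq\KU$, and the canonical map
$\K^\tp=\ZZ\times\BU\to\Omega^\infty\KU$ is an equivalence
\cite[Sections 2.5 and A.7]{PPR}. For $E\in\cF$ put $E^\tp=r\sigma E$.

\subsection{A construction of the module $M$}

Put $R=K(\ZZ)$. For $R$-modules we abbreviate $\pi_i\map_R(X,N)$ as $[X,N]_i$,
and omit the index when $i=0$. Realization gives a ring map $R\to\KU$, which is
an isomorphism on $\pi_0$.

For a $\BGL$-module $N$ let $\Gamma N$ be the $R$-module $(\omega N)(\ZZ)$. The
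unit $\BGL$ is a compact $\BGL$-module. Hence $\Gamma$ preserves colimits, and
it restricts to a symmetric monoidal equivalence between the localizing
subcategory generated by $\BGL$ and the category of $R$-modules. The inverse is
$\BGL\wedge_R-$.

\begin{definition}
For $E\in\cF$ set $M(E)=\Gamma(\BGL\wedge\sigma E)$, and set $M=M(K)$. Call $E$
\emph{cellular} if $\BGL\wedge\sigma E$ lies in the localizing subcategory
generated by $\BGL$.
\end{definition}

The functor $M(-)$ preserves colimits. If $E$ and $E'$ are cellular and $N$ is
any $\BGL$-module, adjunction gives
\begin{gather}
\map(E,\omega N)\simeq\map_R(M(E),\Gamma N),\label{eq:corep}\\
M(E\wedge E')\simeq M(E)\wedge_RM(E'),\qquad
\KU\wedge_RM(E)\simeq\KU\wedge E^\tp.\label{eq:monoidal}
\end{gather}
In particular the realization map $[E,K]\to[E^\tp,\KU]$ is the map
\begin{equation}\label{eq:real}
[M(E),R]\to[M(E),\KU]
\end{equation}
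induced by $R\to\KU$. Smash powers of $R$-modules are always taken over $R$.

Let $Z$ be a finite product of copies of $\K$ and $\Pro^\infty$. By (K2),
$\Sigma^\infty_+Z$ is cellular and $M(\Sigma^\infty_+Z)$ is a free $R$-module on
generators of degree zero. Its $\pi_0$ is $\KU_0(Z^\tp)$
by~\eqref{eq:monoidal}.

\begin{lemma}\label{lem:unstable}
The set of homotopy classes of natural maps $\K^k\to\K$ maps bijectively both to
the set of natural maps $K_0^k\to K_0$ and to
$[(\ZZ\times\BU)^k,\ZZ\times\BU]$.
\end{lemma}

\begin{proof}
The first assertion is Riou's theorem in (K2). The second holds
because~\eqref{eq:real} is bijective for a free module.
\end{proof}

\begin{definition}
A \emph{delooping of $\K$} is a functor $E\in\cF$ with connective values,
together with an equivalence $\Omega^\infty E\to\K$ which is additive on
$\pi_0$.

An $R$-module $X$ is \emph{admissible} if it is connective and satisfies the
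following conditions.
\begin{itemize}
\item[(A1)] The group $\pi_i(H\ZZ\wedge_RX)$ is free for $i=0$, zero for $i=1$,
and torsion for $i\geq2$.
\item[(A2)] For every prime $p$ there is a free $R$-module $X'$, on generators
of degree zero, such that $\cL_pX$ is a retract of $\cL_pX'$.
\end{itemize}
\end{definition}

Let $\Int\subset\QQ[w]$ be the ring of integer-valued polynomials. We prove in
Section~\ref{sec:comp1} that $K$ is cellular, that $K^\tp=\ku$, that
$M^{\wedge n}$ is admissible, and that
\[
\pi_0M^{\wedge n}=\KU_0\bigl((\CP^\infty)^n\bigr)=\Int^{\otimes n}.
\]
Thus $\Hom(\pi_0M^{\wedge n},\ZZ_p)=D_p(\ZZ_p^n)$ by (K5).

By~\eqref{eq:corep}, an element $f\in[K^{\wedge n},K]$ gives a functional
$\pi_0M^{\wedge n}\to\ZZ$. We call its image in $D_p(\ZZ_p^n)$ the
\emph{$p$-adic measure of $f$}. For $n=1$ the functional is the series
$f(t)\in K_0(\Pro^\infty)=\ZZ[[t-1]]$, where $t$ is the class of the universal
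line bundle. The series $t^k$ has measure $\delta_k$.

\subsection{The endomorphisms of $K$}

Set
\[
J^n_p=D_p(\ZZ_p^n)\big/D_p\bigl((\ZZ_p^\times)^n\bigr),\qquad
J^n=\prod_pJ^n_p .
\]
Restriction of measures identifies $J^1_p$ with $D_p(p\ZZ_p)$.

\begin{theorem}\label{thm:main}
For every $n\geq1$, topological realization fits into an exact sequence
\[
0\to J^n\to[K^{\wedge n},K]\to[\ku^{\wedge n},\ku]\to0 .
\]
For every delooping $E$ of $\K$, the map $[E,K]\to[E^\tp,\KU]$ is surjective.
\end{theorem}

\begin{proof}
Let $X$ be $M^{\wedge n}$ or $M(E)$. It is admissible by
Proposition~\ref{prop:admissible}. Since
$[\ku^{\wedge n},\ku]=[\ku^{\wedge n},\KU]$, we have to study the map
$[X,R]\to[X,\KU]$.

Fix a prime $p$. By (K3) there is a cofibre sequence of $R$-modules
\[
H\ZZ_p\to R_p\to\tau_{\geq0}\cL_pR .
\]
Apply $[X,-]_*$. As $X$ is connective, the truncation has no effect in degrees
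$\geq0$. The group $[X,H\ZZ_p]_{-1}$ vanishes by
Proposition~\ref{prop:vanish}(1). We obtain an exact sequence
\begin{equation}\label{eq:padic}
[X,\cL_pR]_1\xrightarrow{\partial}\Hom(\pi_0X,\ZZ_p)\to[X,R_p]\to[X,\cL_pR]\to0 .
\end{equation}
By Proposition~\ref{prop:vanish}(3), the map $[X,\cL_pR]\to[X,\KU_p]$ is
bijective. By the same proposition, $[X,\cL_pR]_1$ is spanned by the products
$a\cdot c$ with
\[
a\in\pi_1\cL_pR=\ZZ[1/p]^\times\otimes\ZZ_p,\qquad c\in[X,\cL_pR].
\]
The boundary map of the localization sequence is, up to sign, the $p$-adic
valuation $v$. Evaluating on $\pi_0X$ gives
$\partial(a\cdot c)=\pm v(a)\,\pi_0(c)$. Since $v(p)=1$, the image of $\partial$
consists exactly of the functionals $\pi_0(c)$. Hence $[X,R_p]\to[X,\KU_p]$ is
surjective with kernel
\begin{equation}\label{eq:kernel}
\coker\bigl([X,\KU_p]\to\Hom(\pi_0X,\ZZ_p)\bigr).
\end{equation}
For $X=M^{\wedge n}$ the map in~\eqref{eq:kernel} is restriction along
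$\Sigma^\infty_+(\CP^\infty)^n\to\ku^{\wedge n}$. Its cokernel is $J^n_p$ by
(K5).

It remains to assemble the primes. Let $N$ be $R$ or $\KU$, and put
$\widehat N=\prod_pN_p$. Then $N$ is the pullback of
$\widehat N\to\widehat N_\QQ\leftarrow N_\QQ$. In both cases
$\pi_1\widehat N_\QQ=0$, because $K_1(\ZZ)$ is finite. So
$[X,\widehat N_\QQ]_1=0$ by Proposition~\ref{prop:vanish}(2), and
\begin{equation}\label{eq:square}
[X,N]=\Bigl(\prod_p[X,N_p]\Bigr)
\times_{\Hom(\pi_0X,\widehat\ZZ\otimes\QQ)}\Hom(\pi_0X,\QQ).
\end{equation}
Only the first factor depends on $N$. Therefore $[X,R]\to[X,\KU]$ is surjective,
and its kernel is the product of the groups~\eqref{eq:kernel}.
\end{proof}

By~\eqref{eq:square} and (K5), an element of $[\ku^{\wedge n},\ku]$ is
determined by its functional on $\Int^{\otimes n}$. For $n=1$ this recovers the
description of $[\ku,\ku]$ as the set of series in $\ZZ[[t-1]]$ whose $p$-adic
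measure is supported on $\ZZ_p^\times$ for every $p$; compare \cite{MST,CCW}.

\begin{corollary}\label{cor:ideal}
\begin{enumerate}
\item A map $f\in[K^{\wedge n},K]$ lies in $J^n$ if and only if it induces the
zero map $K_0^n\to K_0$, and if and only if the induced map $\K^n\to\K$ is null.
\item For $g\in[K^{\wedge m},K^{\wedge n}]$, the map $J^n\to J^m$,
$f\mapsto fg$, is given by composing functionals with $\pi_0M(g)$. It is zero if
$g^\tp=0$.
\end{enumerate}
In particular $J^1$ is an ideal of square zero in $[K,K]$.
\end{corollary}

\begin{proof}
The last two conditions in (1) are equivalent by Lemma~\ref{lem:unstable}. By
the same lemma they hold if $f^\tp=0$. Conversely, they imply that $f$ vanishes
on $(\Pro^\infty)^n$. Then the functional of $f$ is zero, and so $f^\tp=0$.

The first claim in (2) is the naturality of~\eqref{eq:padic} in $X$. The second
follows because $\pi_0M^{\wedge n}\to\KU_0(\ku^{\wedge n})$ is injective. Indeed,
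its composite with the map to $\KU_0(\KU^{\wedge n})$ is the inclusion
$\Int^{\otimes n}\subset\Int[w^{-1}]^{\otimes n}$.
\end{proof}

\subsection{The Frobenius operations}

For a torsion-free commutative ring $A$ and $m\geq1$, let
$\varphi_m\colon A\to A/p$ be the homomorphism $a\mapsto a^{p^m}$. Let
$i_*\colon K(A/p)\to K(A)$ be the transfer along the quotient map. It is natural
in $A$, since $A/p\otimes^{\mathbf L}_AB=B/p$ for torsion-free $B$.

\begin{definition}
Set $\Phi_{p,m}=i_*\varphi_m^*\in[K,K]$ and $\Phi_p=\Phi_{p,1}$.
\end{definition}

\begin{theorem}\label{thm:frobenius}
Let $\theta\in[K,K]$. Then $\Phi_{p,m}\theta$ lies in the factor $D_p(p\ZZ_p)$
of $J^1$. It is the push-forward of the $p$-adic measure of $\theta$ along
multiplication by $p^m$.

In particular $\Phi_{p,m}=\delta_{p^m}$, and the operations $\Phi_{p,m}$ are
linearly independent. The right ideal they generate is dense in the profinite
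group $J^1$.
\end{theorem}

\begin{proof}
Let $j\colon\Spec\ZZ[1/p]\to\Spec\ZZ$ be the inclusion, and let $N$ be the fibre
of $\BGL\to j_*j^*\BGL$. By d\'evissage, $(\omega N)(A)\simeq K(A/p)$ for
$A\in\Sm$, and $\omega N\to K$ is $i_*$. Thus $\Gamma N=K(\FF_p)$, and
$\varphi_m^*\theta$ corresponds by~\eqref{eq:corep} to an $R$-linear map
$g\colon M\to K(\FF_p)$. Since $rN=0$, the operation $\Phi_{p,m}\theta$ lies in
$J^1$.

The functional $\pi_0(g)$ is found by evaluating $\varphi_m^*\theta$ on the
universal line bundle. Frobenius pull-back is a ring homomorphism which raises
line bundles to the $p$-th power. So $\pi_0(g)$ is the series $\theta(t)$ with
$t^{p^m}$ substituted for $t$. On measures this substitution is push-forward
along multiplication by $p^m$. The $p$-completion of $K(\FF_p)\to R$ is the map
$H\ZZ_p\to R_p$ of (K3). Hence the $p$-component of $\Phi_{p,m}\theta$ is the
image of $\pi_0(g)$ in~\eqref{eq:padic}, as asserted.

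Let $\ell\neq p$. By (K3) and Proposition~\ref{prop:vanish}(3),
\begin{equation}\label{eq:ell}
[M,K(\FF_p)_\ell]=[M,\cL_\ell K(\FF_p)]\cong[M,\cL_\ell R].
\end{equation}
The group $[M,R_\ell]$ surjects onto the last one. So the $\ell$-completion of
$g$ factors through the unit $R_\ell\to K(\FF_p)_\ell$. The composite
$R\to K(\FF_p)\to R$ is multiplication by the class of $\FF_p$ in $K_0(\ZZ)$,
which is zero. Thus the $\ell$-component vanishes.

Finally, $[\KU,\KU]=\Hom(\KU_0\KU,\ZZ)$ has dense image in $D_p(\ZZ_p^\times)$,
because $\KU_0\KU$ is free (K5). By Theorem~\ref{thm:main} the measures of the
operations $\theta$ are therefore dense in $D_p(\ZZ_p^\times)$. The sets
$p^m\ZZ_p^\times$ have dense union in $p\ZZ_p$, which gives the last claim.
\end{proof}

In characteristic $p$ no kernel occurs, and one obtains an algebraic form of the
criterion of Madsen, Snaith and Tornehave \cite{MST}.

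\begin{proposition}
On commutative $\FF_p$-algebras, $\theta\mapsto\theta(t)$ is a bijection from
the homotopy classes of natural endomorphisms of $K$ to the set of series in
$\ZZ[[t-1]]$ whose $\ell$-adic measure is supported on $\ZZ_\ell^\times$ for
every $\ell\neq p$.
\end{proposition}

\begin{proof}
The functor $A\mapsto A/p$ is left adjoint to the forgetful functor. So the
group in question is $[K,K(-/p)]=[M,K(\FF_p)]$. Formula~\eqref{eq:square} holds
for $N=K(\FF_p)$, as $K_1(\FF_p)$ is finite. The factor at $p$ is $D_p(\ZZ_p)$.
The factor at $\ell\neq p$ is $D_\ell(\ZZ_\ell^\times)$ by~\eqref{eq:ell}.
\end{proof}

\subsection{Preliminary computations I}\label{sec:comp1}

\begin{proposition}\label{prop:admissible}
Let $E$ be a delooping of $\K$.
\begin{enumerate}
\item $E$ lies in the localizing subcategory of $\cF$ generated by the objects
$\Sigma^\infty_+\K^k$. In particular it is cellular.
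\item $E^\tp$ is connective, with zeroth space $\K^\tp=\ZZ\times\BU$. Moreover
$K^\tp=\ku$.
\item The map $\Pro^\infty\to\K$ classifying the universal line bundle induces
an isomorphism $\KU_0(\CP^\infty)\to\pi_0M(E)$.
\item $M(E)^{\wedge n}$ is admissible for every $n\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a finite pointed set $T$ put $E(T)=\Omega^\infty(T\wedge E)$. This is a
product of $|T|-1$ copies of $\K$. Let $S^n_\bullet$ be the simplicial set
$\Delta^n/\partial\Delta^n$. Since $E$ has connective values,
\begin{equation}\label{eq:segal}
E\simeq\colim_n\Sigma^{-n}\Sigma^\infty B^n,\qquad
B^n=\Omega^\infty\Sigma^nE\simeq|E(S^n_\bullet)| .
\end{equation}
This proves (1).

Realization preserves finite products. Hence $T\mapsto E(T)^\tp$ is a grouplike
special $\Gamma$-space with underlying space $\ZZ\times\BU$.
By~\eqref{eq:segal} its associated spectrum is $E^\tp$. For $E=K$ the counit
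$K^\tp\to r\BGL=\KU$ is an equivalence on zeroth spaces, so it is a connective
cover. This proves (2).

The modules $M(\Sigma^\infty E(S^n_k))$ are retracts of free modules, and they
vanish for $k<n$. So $M(\Sigma^\infty B^n)$ is $n$-connective, and $M(E)$ is
connective.

We now compute $C=H\ZZ\wedge_RM(E)$. Let $H=\KU_0(\ZZ\times\BU)$ be the
Pontryagin ring. By Lemma~\ref{lem:unstable}, the addition of $E$ induces the
usual product on $H$. The module $H\ZZ\wedge_RM(\Sigma^\infty_+E(T))$ is
discrete and equal to $H^{\otimes(T\smallsetminus *)}$. Maps of pointed sets act
on these groups through the product, unit and augmentation of $H$. A diagram of
discrete modules is determined by the underlying diagram of abelian groups.
Thus~\eqref{eq:segal} shows that $C$ depends only on the augmented ring $H$.

Let $\beta_0,\beta_1,\dots$ be the basis of $\KU_0(\CP^\infty)$ dual to the
powers of $t-1$. Then
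\[
H=\ZZ[\beta_0^{\pm1},\beta_1,\beta_2,\dots],
\]
and the augmentation sends $\beta_0$ to $1$ and the other $\beta_i$ to $0$. As an
augmented ring, $H$ is therefore the monoid ring of the commutative monoid
$P\cong\ZZ\oplus\bigoplus_{i\geq1}\mathbb N$ generated by $\beta_0^{\pm1}$ and
the elements $1+\beta_i$. So we may compute $C$ from the discrete $\Gamma$-space
$T\mapsto P^{T\smallsetminus *}$. For $n\geq1$ its value on $S^n_\bullet$ is an
Eilenberg--Mac~Lane space for the group completion $P^{\mathrm{gp}}$.
Consequently
\[
C\simeq H\ZZ\wedge HP^{\mathrm{gp}}\simeq\bigoplus_{i\geq0}H\ZZ\wedge H\ZZ .
\]
The term $n=0$ of~\eqref{eq:segal} induces the map
$H/\ZZ\to\pi_0C=P^{\mathrm{gp}}$ which sends $x\in P$ to $x$. It takes the
$\beta_i$ to a basis. Since $\pi_0M(E)=\pi_0C$, this proves (3).

It follows that $H\ZZ\wedge_RM(E)^{\wedge n}$ is a sum of copies of the
$(n+1)$-fold smash power of $H\ZZ$ over the sphere. That spectrum has
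$\pi_0=\ZZ$, $\pi_1=0$, and finite higher homotopy groups. This is (A1).

By (K6) the counit $\Sigma^\infty\K\to E$ has a natural section after objectwise
$K(1)$-localization. The functor $M(-)$ commutes with smashing with any
spectrum, so it takes objectwise $K(1)$-equivalences to $K(1)$-equivalences.
Hence $\cL_pM(E)$ is a retract of $\cL_pM(\Sigma^\infty_+\K)$, and
$M(\Sigma^\infty_+\K)$ is free. Taking smash powers gives (A2).
\end{proof}

\subsection{Vanishing of certain groups I}

\begin{proposition}\label{prop:vanish}
Let $X$ be an admissible $R$-module and $N$ an $R$-module.
\begin{enumerate}
\item $[X,H\ZZ_p]_{-1}=0$ and $[X,H\ZZ_p]=\Hom(\pi_0X,\ZZ_p)$.
\item If $N$ is rational, then $[X,N]_i=\Hom(\pi_0X,\pi_iN)$.
\item If $N$ is $K(1)$-local at $p$ and $\pi_iN$ is a finitely generated
$\ZZ_p$-module, then composition gives an isomorphism
\[
\pi_iN\otimes_{\ZZ_p}[X,\cL_pR]\to[X,N]_i .
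\]
\end{enumerate}
\end{proposition}

\begin{proof}
One has $\map_R(X,H\ZZ_p)=\map_{H\ZZ}(H\ZZ\wedge_RX,H\ZZ_p)$. So (1) follows
from (A1) and the universal coefficient theorem.

A basis of $\pi_0X$ defines a map from a free module to $X$. Its cofibre $Q$ is
connective, and $H\ZZ\wedge_RQ$ is rationally trivial by (A1). The lowest
nonzero homotopy group of $Q_\QQ$ would survive in $H\ZZ\wedge_RQ_\QQ$. Hence
$Q_\QQ=0$, which gives (2).

The map in (3) is natural in $\cL_pX$. By (A2) it suffices to treat a free
module. Since $\pi_0\cL_pR=\ZZ_p$ by (K3), the map is then
$\pi_iN\otimes_{\ZZ_p}\prod\ZZ_p\to\prod\pi_iN$. This is bijective because
$\pi_iN$ is finitely presented.
\end{proof}

\section{Products, traces, negative $K$-groups}

\subsection{Uniqueness of the ring spectrum $K$}

Let $\mu\in[K\wedge K,K]$ be the usual product. In this section associativity,
commutativity and multiplicativity refer to the homotopy category of $\cF$.

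For $f\in[K^{\wedge n},K]$ define elements of $[K^{\wedge(n+1)},K]$ by
\[
d^0f=\mu(1\wedge f),\qquad
d^if=f(1^{\wedge(i-1)}\wedge\mu\wedge1^{\wedge(n-i)}),\qquad
d^{n+1}f=\mu(f\wedge1),
\]
where $1\leq i\leq n$. Put $d=\sum(-1)^id^i$. The kernels $J^n$ of realization
form a subcomplex.

\begin{theorem}\label{thm:products}
Let $\mu'\in[K\wedge K,K]$ be associative and induce the tensor product on
$K_0$. Then there is a unique $g\in1+J^1$ with $\mu'=g^{-1}\mu(g\wedge g)$.

Thus these products form a torsor under the uncountable group
$\prod_pD_p(p\ZZ_p)$, and all of them are commutative and unital.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:ideal}(1), the pairings which induce the tensor product
are the maps $\mu+e$ with $e\in J^2$. By Corollary~\ref{cor:ideal}(2), the
composites $e(e\wedge1)$ and $e(1\wedge e)$ vanish. Expanding the associativity
law shows that $\mu+e$ is associative if and only if $de=0$.

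Let $g=1+\theta$ with $\theta\in J^1$, so that $g^{-1}=1-\theta$. In the
expansion of $g^{-1}\mu(g\wedge g)$, every term containing $\theta$ at least
twice is an element of $J^1$ or $J^2$ precomposed with a map whose realization
is zero. Such terms vanish. Hence
\[
g^{-1}\mu(g\wedge g)=\mu+d\theta .
\]
The theorem now says that $0\to J^1\to J^2\to J^3$ is exact. This is proved in
Proposition~\ref{prop:acyclic} below.
\end{proof}

\begin{corollary}
The only unital multiplicative elements of $[K,K]$ are the identity and the
duality $P\mapsto P^\vee$.
\end{corollary}

\begin{proof}
Let $f$ be such an element. By Lemma~\ref{lem:cofaces} its functional
$\Int\to\ZZ$ is a ring homomorphism, hence evaluation at an integer $k$. The
measure $\delta_k$ is supported on $\ZZ_p^\times$ for every $p$, so $k=\pm1$.
After composing with the duality if necessary, we have $f=1+\theta$ with
$\theta\in J^1$. The uniqueness in Theorem~\ref{thm:products} gives $\theta=0$.
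\end{proof}

\begin{theorem}\label{thm:unique}
Let $E$ be a functor from commutative rings to connective spectra, with an
associative pairing $E\wedge E\to E$. Let $h\colon\Omega^\infty E\to\K$ be a
natural equivalence of spaces which induces ring isomorphisms
$\pi_0E(A)\cong K_0(A)$. Then there is exactly one multiplicative $f\in[E,K]$
with $\Omega^\infty f\simeq h$, and it is an equivalence.
\end{theorem}

\begin{proof}
The functor $E$ is a delooping of $\K$. Put $Y=E^\tp$. By
Lemma~\ref{lem:unstable}, $h$ respects addition and multiplication up to
homotopy. Hence so does $h^\tp\colon\Omega^\infty Y\to\ZZ\times\BU$.

Multiplication by the Bott class in $\pi_2Y$ defines a map $Y\to\Sigma^{-2}Y$.
On zeroth spaces it is the Bott equivalence
$\ZZ\times\BU\to\Omega^2(\ZZ\times\BU)$. So all even spaces of the telescope
$Y'=\colim_k\Sigma^{-2k}Y$ are identified with $\ZZ\times\BU$, and its structure
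maps are homotopic to those of $\KU$. By the Milnor exact sequence, these
identifications come from a map $Y'\to\KU$. Restricting it gives a map $Y\to\KU$
which induces $h^\tp$ on zeroth spaces.

By Theorem~\ref{thm:main} this map lifts to some $f_0\in[E,K]$.
Lemma~\ref{lem:unstable} shows that $\Omega^\infty f_0\simeq h$. So $f_0$ is an
equivalence. By Corollary~\ref{cor:ideal}, the maps $f$ with
$\Omega^\infty f\simeq h$ are exactly the maps $gf_0$ with $g\in1+J^1$.
Transport the pairing of $E$ to $K$ along $f_0$. Theorem~\ref{thm:products}
shows that exactly one of the maps $gf_0$ is multiplicative.
\end{proof}

\subsection{Preliminary computations II}

For a profinite set $T$ with a base point $1$, define $d^i\colon T^n\to T^{n+1}$
as follows. The map $d^0$ inserts $1$ on the left, and $d^{n+1}$ inserts $1$ on
the right. For $1\leq i\leq n$, the map $d^i$ repeats the $i$-th coordinate.

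\begin{lemma}\label{lem:cofaces}
The map $\pi_0M(\mu)$ is the multiplication of $\Int$. The map
$d^i\colon J^n\to J^{n+1}$ is given on each factor $J^n_p$ by push-forward of
measures along $d^i\colon\ZZ_p^n\to\ZZ_p^{n+1}$.
\end{lemma}

\begin{proof}
The first claim can be checked in the ring $\KU_0\KU=\Int[w^{-1}]$, into which
$\pi_0M$ embeds. The dual of multiplication of functions is push-forward along
the diagonal. With Corollary~\ref{cor:ideal}(2), this settles the cases
$1\leq i\leq n$.

Let $c\colon M\to R$ correspond to the identity of $K$. Its measure is
$\delta_1$. If $f$ corresponds to $\tilde f\colon M^{\wedge n}\to R$, then
$d^0f$ corresponds to $c\wedge_R\tilde f$. For $f\in J^n$, the $p$-completion of
$\tilde f$ factors as $M^{\wedge n}\xrightarrow{\nu}H\ZZ_p\to R_p$, where the
measure $\nu$ represents the $p$-component of $f$. Then $c\wedge_R\tilde f$
factors in the same way through $c\wedge_R\nu$, which is the measure
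$\delta_1\otimes\nu$. The case $i=n+1$ is symmetric.
\end{proof}

\subsection{Vanishing of certain groups II}

\begin{proposition}\label{prop:acyclic}
The complex $0\to J^1\xrightarrow{d}J^2\xrightarrow{d}J^3\to\cdots$ is exact.
\end{proposition}

\begin{proof}
Let $T$ be a finite pointed set, and consider the complex $\ZZ_p[T^n]$,
$n\geq0$. Define $s(x_1,\dots,x_n)$ to be $(x_2,\dots,x_n)$ if $x_1=1$, and zero
otherwise. In degrees $n\geq1$ one has $sd^0=\mathrm{id}$ and $sd^i=d^{i-1}s$
for $i\geq1$. Hence $sd+ds=\mathrm{id}$ in these degrees. The differential in
degree zero vanishes. Therefore
\[
0\to D_p(T)\to D_p(T^2)\to D_p(T^3)\to\cdots
\]
is exact. Inverse limits of compact groups are exact, so the same holds for
profinite $T$. By Lemma~\ref{lem:cofaces}, $J^\bullet_p$ is the quotient of the
exact complex for $T=\ZZ_p$ by the exact subcomplex for $T=\ZZ_p^\times$.
\end{proof}

\subsection{The cyclotomic trace}

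Let $F$ be a lax symmetric monoidal localizing invariant, such as
$\mathrm{THH}$ or $\TC$, evaluated on perfect complexes. It is a Zariski sheaf
of $K$-algebras \cite{BGT2} and satisfies the projective bundle formula. It need
not be homotopy invariant.

\begin{theorem}\label{thm:trace}
\begin{enumerate}
\item On commutative rings there is an equivalence
$\map(K,F)\simeq\map_R(M,F(\ZZ))$, natural in $F$.
\item The cyclotomic trace induces a bijection $[K,K_p]\to[K,\TC_p]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $F'=K\wedge_RF(\ZZ)=\omega(\BGL\wedge_RF(\ZZ))$. By~\eqref{eq:corep},
$\map(K,F')\simeq\map_R(M,F(\ZZ))$. The projective bundle formula shows that the
canonical map $F'\to F$ is an equivalence on products of full flag varieties.
The map for a product of Grassmannians is a retract of the map for its flag
bundle, so it is an equivalence too.

By (K7), $F$ takes the same value on $(\ZZ\times\Gr)^k$ as on
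$(\ZZ\times\colim_n\Vect_n)^k$. On local rings the map
$\ZZ\times\colim_n\Vect_n\to\K$ is a plus construction, hence an equivalence
after $\Sigma^\infty_+$. So this value is $\map(\Sigma^\infty_+\K^k,F)$. The
same holds for $F'$ by (K2). Proposition~\ref{prop:admissible}(1) now gives
$\map(K,F')\simeq\map(K,F)$, which proves (1).

For (2), recall from (K4) that $K(\ZZ_p)_p$ is the connective cover of
$\TC(\ZZ)_p$. We must show that $[M,R_p]\to[M,K(\ZZ_p)_p]$ is bijective. The
sequence~\eqref{eq:padic} maps to the exact sequence obtained from
\[
H\ZZ_p\to K(\ZZ_p)_p\to K(\QQ_p)_p .
\]
Put $L=\cL_pK(\QQ_p)$ and $B=\pi_0L/\ZZ_p$. By (K4) and
Proposition~\ref{prop:vanish}(3), we have
$[M,K(\QQ_p)_p]_1=\pi_1L\otimes_{\ZZ_p} D_p(\ZZ_p^\times)$. As in the proof of
Theorem~\ref{thm:main}, its image in $D_p(\ZZ_p)$ is $D_p(\ZZ_p^\times)$. For
the same reasons, $[M,K(\QQ_p)_p]$ is the kernel of
\[
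[M,L]=\pi_0L\otimes_{\ZZ_p}D_p(\ZZ_p^\times)\to
\Hom(\pi_0M,B)=B\otimes_{\ZZ_p}D_p(\ZZ_p).
\]
The module $D_p(\ZZ_p^\times)$ is flat and is a direct summand of $D_p(\ZZ_p)$.
So this kernel is $D_p(\ZZ_p^\times)=[M,\cL_pR]$. Thus both $[M,R_p]$ and
$[M,K(\ZZ_p)_p]$ are extensions of $D_p(\ZZ_p^\times)$ by $J^1_p$, and the five
lemma applies.
\end{proof}

\subsection{$\Phi_p$ as an operation on negative $K$-groups}

The operation $\Phi_p$ is induced by an exact endofunctor of the category of
perfect complexes, natural in the torsion-free ring $A$. So it also acts on
nonconnective $K$-theory and on Weibel's homotopy $K$-theory $\KH$. On $\Sm$
these theories agree with $K$.

\begin{theorem}\label{thm:negative}
The operation $\Phi_p$ is zero on $K_n(A)$ for all $A$ and all $n\geq0$. For
every prime $p$ there are a finitely generated torsion-free commutative ring $A$
and an integer $n>0$ such that $\Phi_p$ is nonzero on $K_{-n}(A)$.
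\end{theorem}

\begin{proof}
The first statement follows from Corollary~\ref{cor:ideal}(1).

By Theorem~\ref{thm:frobenius}, the map $M\to R_p$ defined by $\Phi_p$ is
nonzero. By~\eqref{eq:segal} the module $M$ has countably many cells, so it is a
sequential colimit of finite $R$-modules $X_k$. The groups $[X_k,R_p]_1$ are
finitely generated $\ZZ_p$-modules by (K3), so their $\varprojlim^1$ vanishes.
Hence $\Phi_p$ is nonzero on some $X_k$.

The $\BGL$-module $\BGL\wedge_RX_k$ is compact, and it maps to
$\BGL\wedge\sigma K$. Use~\eqref{eq:segal} for $E=K$, and note that
$\Sigma^\infty B^n$ is a retract of $\Sigma^\infty_+B^n$. It follows that this
map factors through $\Sigma^{-n}\BGL\wedge\sigma\Sigma^\infty_+B^n$ for some
$n>0$. Write $B^n$ as a filtered colimit of functors $Z_S$ as in
Lemma~\ref{lem:model}. The map then factors through the term belonging to some
$Z_S$. The resulting class $x\colon\Sigma^{-n}\Sigma^\infty_+Z_S\to K$ satisfies
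$\Phi_px\neq0$. By Lemma~\ref{lem:model}, $x$ is an element of $\KH_{-n}(A_S)$
for a torsion-free ring $A_S$.

Natural transformations extend to rings without unit by unitalization, and they
commute with the boundary isomorphisms
$\KH_{-n}(A_S)\cong\KH_{-n-j}(\Omega^jA_S)$. By (K8), for large $j$ the image of
$x$ comes from a class
\[
y\in K_{-n-j}(\ZZ\oplus\Omega^jA_S).
\]
Thus $\Phi_py\neq0$. Since $K$-groups commute with filtered colimits, $y$ comes
from a finitely generated subring $A$. This ring has the required property.
\end{proof}

The proof gives no explicit ring and no bound on $n$.

\appendix

\section{Singular models}

\begin{lemma}\label{lem:model}
Every functor $Z$ from $\Sm$ to spaces is a filtered colimit of functors $Z_S$
with the following property. There are a torsion-free commutative ring $A_S$ and
an equivalence
\[
\KH(A_S)\simeq\map(\Sigma^\infty_+Z_S,K)
\]
which commutes with all natural endomorphisms of $\KH$ on torsion-free rings.
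\end{lemma}

\begin{proof}
Write $Z$ as the realization of a simplicial set-valued functor which in each
degree is a coproduct of functors $\Spec A_s$ with $A_s\in\Sm$. Forgetting the
degeneracies does not change the realization. The indices $s$ form a
semi-simplicial set, and each face operator gives a homomorphism
$A_{d_is}\to A_s$. For a finite semi-simplicial subset $S$, let $Z_S$ be the
realization of the corresponding part. Then $Z$ is the filtered colimit of the
$Z_S$.

Put $A[\Delta^k]=A[x_0,\dots,x_k]/(\sum x_i-1)$ and
$A[\partial\Delta^k]=A[\Delta^k]/(x_0\cdots x_k)$. Let $A_S$ be the ring of
families $f_s\in A_s[\Delta^{\dim s}]$, $s\in S$, such that the restriction of
$f_s$ to the $i$-th face is the image of $f_{d_is}$. This ring is torsion-free.
It is the end, over the semi-simplex category, of the rings
$\prod_{\dim s=k}A_s[\Delta^l]$.

Let $G_S$ be the homotopy end of the spectra
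$\prod_{\dim s=k}\KH(A_s[\Delta^l])$. Homotopy invariance gives
$G_S\simeq\map(\Sigma^\infty_+Z_S,K)$, and there is a canonical map
$\KH(A_S)\to G_S$. Both maps are induced by ring homomorphisms, so they commute
with natural endomorphisms.

It remains to see that the second map is an equivalence. Suppose that $S$ arises
from $S'$ by attaching a $k$-simplex $s$. Then
\[
A_S=A_{S'}\times_{A_s[\partial\Delta^k]}A_s[\Delta^k].
\]
This is a Milnor square, and $\KH$ takes it to a cartesian square by (K8). The
spectrum $G_S$ lies in the analogous cartesian square. Here
$A_s[\partial\Delta^k]$ is the ring attached to the semi-simplicial set
$\partial\Delta^k$ with constant coefficients $A_s$. The claim follows by
induction on the dimension and on the number of simplices.
\end{proof}

\section{Some results on $K$-theory}\label{app:K}

\begin{itemize}
\item[(K1)] (Bhatt--Lurie; see \cite[Appendix A]{EHKSY}.) The functor $\K$ on
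commutative rings is left Kan extended from smooth $\ZZ$-algebras.

\item[(K2)] On smooth $\ZZ$-schemes, $\K$ is the motivic localization of
$\ZZ\times\Gr$ \cite{MV}. The $\BGL$-modules $\BGL\wedge\Gr_+$ and
$\BGL\wedge\Pro^\infty_+$ are countable sums of copies of $\BGL$
\cite{GS,NSO1}. Homotopy classes of maps $\K^k\to\K$ correspond bijectively to
natural maps of sets $K_0^k\to K_0$ \cite[Section 1.1]{R}. By Jouanolou's trick
one may restrict to affine schemes here.

\item[(K3)] The groups $K_i(\ZZ)$ are finitely generated (Quillen). One has
$K(\FF_p)_p\simeq H\ZZ_p$ \cite{Q}, so the localization sequence becomes
$H\ZZ_p\to K(\ZZ)_p\to K(\ZZ[1/p])_p$. The last term is the connective cover of
$\cL_pK(\ZZ[1/p])=\cL_pK(\ZZ)$. For $\ell\neq p$, the spectrum $K(\FF_p)_\ell$
is the connective cover of $\cL_\ell K(\FF_p)$. The last two statements are
cases of the Quillen--Lichtenbaum theorem. They are stated in this form, for all
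primes including $2$, in \cite[Section 2.2]{CL}.

\item[(K4)] The trace identifies $K(\ZZ_p)_p$ with the connective cover of
$\TC(\ZZ_p)_p\simeq\TC(\ZZ)_p$ \cite{HM}. The field $\QQ_p$ has cohomological
dimension $2$, so $K(\QQ_p)_p\to\cL_pK(\QQ_p)$ is bijective on $\pi_i$ for
$i\geq1$ and injective on $\pi_0$ \cite{RO}. The homotopy groups of the target
are finitely generated $\ZZ_p$-modules, by Thomason's spectral sequence
\cite{T}.

\item[(K5)] One has $\KU_0(\CP^\infty)=\Int$ with $\beta_i=\binom wi$, and
$\KU_0\KU=\Int[w^{-1}]$, $\KU_1\KU=0$ \cite{AHS}. The group $\KU_0\KU$ is free
\cite{AC}. By Mahler's theorem, $\Int/p^k$ is the ring of continuous functions
$\ZZ_p\to\ZZ/p^k$, and inverting $w$ restricts these functions to
$\ZZ_p^\times$. The map $\ku\to\KU$ is a $K(1)$-equivalence. It follows that
restriction to $(\CP^\infty)^n$ identifies $[\ku^{\wedge n},\KU_p]$ with the
subgroup $D_p((\ZZ_p^\times)^n)$ of
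$\Hom(\Int^{\otimes n},\ZZ_p)=D_p(\ZZ_p^n)$.

\item[(K6)] The functor $\cL_p$ on spectra factors through $\Omega^\infty$, by a
functor defined on pointed spaces \cite{B,Ku}. Apply that functor to the unit
$\Omega^\infty Y\to\Omega^\infty\Sigma^\infty\Omega^\infty Y$. This gives a
section of $\cL_p\Sigma^\infty\Omega^\infty Y\to\cL_pY$ which is natural in $Y$.

\item[(K7)] Let $\Vect_n$ be the stack of vector bundles of rank $n$, and let
$F$ be a lax symmetric monoidal localizing invariant. Then
$F(Y\times\Vect_n)\to F(Y\times\Gr(n,\infty))$ is an equivalence for every
smooth scheme $Y$. The homotopy of either side is the ring of power series in
the Chern classes \cite{AI}.

\item[(K8)] The functor $\KH$ is homotopy invariant and takes Milnor squares to
cartesian squares \cite{We}. Put $\Omega A=x(x-1)A[x]$, a ring without unit. For
$n\geq0$ one has $\KH_{-n}(A)=\colim_jK_{-n-j}(\Omega^jA)$, the colimit being
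taken along boundary maps \cite[Section 8.1]{CT}.
\end{itemize}

\end{document}
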